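\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Finite-Size Scaling of the Complete Excitation Spectrum at the Yang-Lee Edge Singularity of the 2D Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove finite-size scaling for the whole transfer matrix spectrum of the square-lattice Ising model at its Yang-Lee edge, in an explicit range of high temperatures. On a cylinder of circumference $N$, the $k$-th excitation energy lies between two constant multiples of $\log^2(k+1)/N$, for all $N\ge3$ and all $k$. The lowest excited level is real and non-degenerate, and the effective central charge stays bounded away from zero and infinity. The $(A_4,A_1)$ minimal conformal field theory predicts these laws. The proof uses neither integrability nor conformal invariance.
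\end{abstract}

The edge of the Yang-Lee zeros \cite{YL} has been treated as a critical point since the work of Fisher \cite{Fisher}. In two dimensions, Cardy \cite{Cardy85} identified it with the $(A_4,A_1)$ minimal conformal field theory (CFT). If this is right, every low-lying excitation energy on a cylinder of circumference $N$ vanishes like $1/N$, with a known coefficient.

For the Ising model, the evidence has been numerical. Early studies measured the leading exponent and the central charge \cite{Uzelac,ISZ,Gehlen}. Wydro and McCabe \cite{WM} extrapolated the low-lying levels of quantum Ising chains with at most 12 sites, and found the predicted energies and degeneracies. Later studies have treated the Ising field theory \cite{XZ} and other quantum models \cite{AT}. An integrable height model in the same class has also been analysed, with the patterns of zeros of its eigenvalues taken from numerical diagonalization \cite{Ardonne,BDP}. Rigorous work on the Ising model has concerned the position of the edge \cite{PR,CJN,JN,BCS}. We know of no theorem that gives the order of even the first gap at the edge.

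This article proves, up to constant factors, the scaling laws that were tested in \cite{WM}. It does so for all levels and all sizes at once. The result concerns the isotropic Ising model at high temperature. It does not determine the limiting numbers, and it does not cover the anisotropic limit that gives the quantum chain.

For a ring of $N\ge3$ spins with coupling $J>0$ and imaginary field $iB$, the transfer matrix is
\begin{equation}
T(\sigma,\sigma')=\exp\sum_{n=1}^N\bigl(J\sigma_n\sigma_{n+1}+J\sigma_n\sigma'_n+iB\sigma_n\bigr).
\end{equation}
Its eigenvalues, repeated according to algebraic multiplicity, are ordered so that $|\Lambda_0|\ge|\Lambda_1|\ge\cdots$. The energies are $E_k(N)=-\log|\Lambda_k|$. The partition function of the $N\times M$ torus is $Z_{N,M}=\Tr T^M$. Let $B_L$ be the first positive zero of $Z_{L,L}$ as a function of $B$. The Yang-Lee edge is $B_c=\inf_{L\ge3}B_L$, and we shall see that $B_L\to B_c$ in our range of temperatures. Spin reversal shows that $Z_{L,L}$ vanishes at $B=\pi/2$ for odd $L$, so $B_c\le\pi/2$.

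CFT makes three predictions at $B=B_c$ \cite{Cardy86,ISZ}. First, the ground state energy is $Ne_\infty-\pi C_{\rm eff}/(6N)+\cdots$, with $C_{\rm eff}=2/5$. Second, the lowest excited level is non-degenerate. Third, $N(E_k-E_0)$ has a limit for each $k$, and by Cardy's formula these limits grow like $3\log^2k/(2\pi C_{\rm eff})$.

\begin{theorem}
Suppose that
\begin{equation}\label{H}
B_c>4\arctan\sqrt{\tanh J},
\end{equation}
which holds whenever $\tanh J\le1/25$. Set $B=B_c$. There are constants $e_\infty$ and $0<c<K<\infty$, depending only on $J$, such that for every $N\ge3$:
\begin{enumerate}
\item[(a)] $c/N\le Ne_\infty-E_0(N)\le K/N$.
\item[(b)] $\Lambda_0$ and $\Lambda_1$ are real, and $\Lambda_0>\Lambda_1>|\Lambda_2|$.
\item[(c)] For every $1\le k<2^N$,
\[
c\,\frac{\log^2(k+1)}{N}\le E_k(N)-E_0(N)\le K\,\frac{\log^2(k+1)}{N}.
\]
\end{enumerate}
\end{theorem}

The normalized energies $(E_k-E_0)/(E_1-E_0)$, which are the quantities measured in \cite{WM}, are therefore comparable to $\log^2(k+1)$ uniformly in $N$. Every sequence $N\to\infty$ has a subsequence along which all the $N(E_k-E_0)$ converge. The limit is an infinite discrete spectrum with finite degeneracies.

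We quote two results on the zeros. Camia, Jiang and Newman \cite[Theorem 2]{CJN} proved that, on any finite ferromagnetic graph, the first zero is a non-increasing function of the couplings. Peters and Regts \cite[Theorem A]{PR} proved that, for $w=\tanh J<1/3$, no graph of maximum degree four has a zero with
\[
|B|<\max_{0\le\theta<\pi/2}\bigl[\theta-3\arctan(w\tan\theta)\bigr].
\]
This is their parabolic parameter, written in our variables. For $w\le1/25$, the choice $\theta=\pi/3$ gives $B_c\ge\pi/3-3\sqrt3/25>4/5\ge4\sqrt w$. This verifies (\ref{H}) in the stated range.

The proof starts from an exact mapping of the Ising model to a hard-core gas with negative activities. Kurtze and Fisher \cite{KF} found such a mapping, to dimers, in the limit of infinite temperature. At finite temperature the two singularities have been identified by field-theoretic arguments \cite{LF,PF}. The cluster expansion of the gas has terms of one sign, so it defines a positive measure on clusters. We show that clusters of diameter at least $R$ have density of order $R^{-2}$, and then turn this into bounds on the eigenvalues. Below, $c$ and $K$ are positive constants that depend only on $J$ and may change from line to line.

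\bigskip

We first recall the positivity properties of such gases. They go back to Shearer \cite{Shearer} and to Scott and Sokal \cite{SS}, and the tree recursion is that of \cite{SS,Weitz}. Let $G$ be a finite set of particles with weights $p_x\ge0$ and a symmetric adjacency relation. Write $\partial S$ for the set of particles adjacent to a particle of $S$. Define
\[
\Xi(G)=\sum_I\prod_{x\in I}(-p_x),
\]
where $I$ runs over the sets of pairwise non-adjacent particles. Call $G$ \emph{admissible} if $\Xi(G')>0$ for all $G'\subset G$. An infinite gas is admissible if all its finite subsets are. For $x\in G$,
\begin{equation}\label{rec}
\Xi(G)=\Xi(G\setminus x)-p_x\Xi(G\setminus x\setminus\partial x)
=\Xi(G\setminus x)\,[1-r_x(G)],
\end{equation}
which defines $r_x(G)$. We set $r_x(G)=0$ for $x\notin G$.

By (\ref{rec}), $\Xi$ decreases as the set grows, provided that all these partition functions are non-negative. This gives a \emph{continuity principle}: if the weights move continuously from admissible values, then $G$ stays admissible until $\Xi(G)$ itself vanishes.

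Fix an order $y_1,y_2,\dots$ on the neighbours of each $x$, and put $G_i=G\setminus\{x,y_1,\dots,y_{i-1}\}$. Removing the neighbours one at a time gives
\begin{equation}\label{tree}
r_x(G)=p_x\prod_i\,[1-r_{y_i}(G_i)]^{-1}.
\end{equation}
Expand the geometric series and iterate. Then $r_x(G)$ becomes a sum over rooted plane trees, labelled by particles of $G$ and weighted by the product of the $p$'s. The root is labelled $x$. The children of a vertex carry adjacent labels, listed in the fixed order, with repetitions allowed. Every branch $x_0,x_1,\dots$ obeys the following rule:
\begin{equation}\label{rule}
\text{for $i<j$, \ $x_j$ is neither $x_i$ nor a neighbour of $x_i$ that precedes $x_{i+1}$.}
\end{equation}
By induction, the series converges when all proper subsets of $G$ are admissible. In that case $G$ is admissible exactly when its sum is less than 1. In particular, lowering the weights preserves admissibility.

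A \emph{forest} $F$ is a non-empty sequence of such trees with a common root label. Let $p^F$ be its weight and $|F|$ its number of vertices. The derivative of $-\log\Xi$ with respect to $\log p_x$ is $r_x/(1-r_x)$, so
\begin{equation}\label{mass}
-\log\Xi(G)=\sum_F\frac{p^F}{|F|}=\sum_{C\subset G}\mu(C).
\end{equation}
Here $\mu(C)$ collects the forests whose set of labels is $C$. It is a power series with non-negative coefficients. It does not depend on $G$ or on the orders, and it vanishes unless $C$ is connected. We call connected sets \emph{clusters}, and $\mu(C)$ the \emph{mass} of $C$. We write $\mu_G(\cdots)$ for the total mass of the clusters in $G$ with a stated property. Thus
\begin{equation}\label{remove}
\Xi(G\setminus U)/\Xi(G)=\exp\mu_G(C\text{ meets }U).
\end{equation}
It follows that $\mu_G(x\in C)=-\log(1-r_x)$ and $r_x=p_x\exp\mu_{G\setminus x}(C\text{ meets }\partial x)$. Expanding both to first order gives, coefficient by coefficient,
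\begin{equation}\label{add}
\mu(C\cup x)\ge p_x\,\mu(C)\qquad(x\in\partial C\setminus C).
\end{equation}

The next inequality plays the role that the van den Berg--Kesten inequality \cite{BK} has in percolation.

\begin{lemma}\label{L:two}
Let $G$ be admissible, let $U\subset G$, and put $m=\mu_G(C\text{ meets }U)$ and $A=\sum_{x\in U}r_x((G\setminus U)\cup x)$. Then
\[
A\le m,\qquad \mu_G(|C\cap U|\ge2)\le m^2/2 .
\]
\end{lemma}

\begin{proof}
The clusters with $C\cap U=\{x\}$ have mass $-\log[1-r_x((G\setminus U)\cup x)]$. Hence $A\le\mu_G(|C\cap U|=1)\le m$. Now add the particles of $U$ to $G\setminus U$ one at a time. By (\ref{rec}) and monotonicity, adding $x$ lowers $\Xi$ by at most $p_x\Xi(G\setminus U\setminus\partial x)$. Therefore $e^{-m}\ge1-A$, and the mass in question is at most $m-(1-e^{-m})\le m^2/2$.
\end{proof}

\bigskip

We now map the Ising model to such a gas. The first step is a change of basis on each edge, of the kind used for vertex models \cite{Wegner}. By (\ref{H}), we can choose angles $0<\alpha<\alpha'$ with
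\[
\tan\alpha\,\tan\alpha'=\tanh J,\qquad 4\alpha'<B_c .
\]
Put $\psi=\alpha'-\alpha$ and $t=\sin2\alpha/\sin2\alpha'\in(0,1)$. Then
\begin{equation}\label{edge}
e^{J\sigma\sigma'}=\frac{e^{-J}}{1-t}\Bigl[e^{-i\alpha(\sigma+\sigma')}-t\,e^{-i\alpha'(\sigma+\sigma')}\Bigr].
\end{equation}
Indeed, the bracket equals $1-t$ for unequal spins. For equal spins it equals $\sin2\psi/\sin2\alpha'$. The ratio of the second value to the first is $\cos\psi/\cos(\alpha+\alpha')=e^{2J}$.

Insert (\ref{edge}) on every edge, and call an edge occupied if it takes the second term. The spins can now be summed independently. A site with $n$ unoccupied edges contributes $2\cos(\phi+n\psi)$, where $\phi=B-4\alpha'$. Suppose that $4\alpha'\le B<\pi/2+4\alpha$. This interval contains $B_c$ in its interior. Let $u=-\log\cos$, and let $\Delta$ be the forward difference with step $\psi$. Newton's formula gives
\[
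u(\phi+n\psi)=u(\phi)+\sum_{j=1}^n\binom nj\nu_j,\qquad \nu_j=\Delta^ju(\phi).
\]
The Taylor series of $u$ converges on $(-\pi/2,\pi/2)$ and consists of even powers with positive coefficients. Since $\phi\ge0$, it follows that $\nu_1,\dots,\nu_4$ are positive. Put $q_j=1-e^{-\nu_j}$. The site then contributes $2\cos\phi$, times a factor $1-q_{|A|}$ for each non-empty set $A$ of its unoccupied edges.

This is a hard-core gas with two kinds of particle. Each edge $e$ is an \emph{edge particle} of weight $t$. Each pair $(v,A)$, where $A$ is a non-empty set of edges at the site $v$, is a \emph{site particle} of weight $q_{|A|}$. The only adjacencies are between $(v,A)$ and the edges in $A$. We have shown that, for $N,M\ge3$,
\begin{equation}\label{map}
Z_{N,M}=g^{NM}\,\Xi(N\times M\text{ torus}),\qquad g=2e^{-2J}(1-t)^{-2}\cos\phi>0 .
\end{equation}

The same definition gives a gas in the plane and on the cylinder of circumference $N$. The planar gas is connected and has all the symmetries of the square lattice. We place $(v,A)$ at $v$ and each edge particle at its midpoint. The axis of the cylinder is horizontal. The \emph{width} and \emph{height} of a cluster are its horizontal and vertical extents, and $\diam C$ is the larger of the two. The orders on neighbours are chosen to be translation invariant.

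\begin{lemma}\label{L:cover}
If the planar gas is admissible, so is the gas on every cylinder and torus with periods at least 3.
\end{lemma}

\begin{proof}
The projection from the plane is a bijection on the neighbours of each particle. So a tree on the quotient has a unique lift, once a lift of its root is chosen. The lift obeys (\ref{rule}), because a violation would project to a violation. Hence, for a finite set $\bar G$ in the quotient, the series for $r_{\bar x}(\bar G)$ is part of the series for $\sup_Gr_x(G)\le1$. It omits terms of positive weight, for instance the shortest paths in the plane that have more than $|\bar G|$ particles. So $r_{\bar x}(\bar G)<1$, and induction on $|\bar G|$ completes the proof.
\end{proof}

This lifting is Godsil's path-tree idea \cite{Godsil}. A covering inequality for the first zero of general Ising ferromagnets is the subject of a recent conjecture \cite{Watanabe}, which we do not use.

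From now on, the \emph{gas at parameter $z$} has edge weight $t$ and site weights $zq_j$, where the $q_j$ are evaluated at $B_c$. Unless stated otherwise, $z=1$.

\begin{lemma}\label{L:crit}
The planar gas is admissible for $z\le1$, and is not admissible for any $z>1$. Moreover, $B_L\to B_c$.
\end{lemma}

\begin{proof}
Raise the coupling from $0$ to $J$, keeping $\tan\alpha'/\tan\alpha$ fixed and keeping $B=4\alpha'$. At the start, $q_j=0$ and $t<1$, so every torus is admissible. Along the way $B$ stays below the first zero, by the monotonicity theorem of \cite{CJN}. Next, raise $B$ at fixed $J$. By (\ref{map}) and the continuity principle, every $L\times L$ torus is admissible for $4\alpha'\le B<B_c$. So is every finite planar set, because it fits in a large torus.

At $B_c$, all the planar $\Xi(G)$ are therefore non-negative. Suppose that one vanishes, take a minimal such $G$, and take $x\in\partial G\setminus G$. Then $\Xi(G\cup x)=-p_x\Xi(G\setminus\partial x)<0$, a contradiction. This proves admissibility for $z\le1$.

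Suppose that the planar gas were admissible for all $B\in[B_c,B_c+\eta]$, with $\eta>0$. Lemma \ref{L:cover} would give $B_L>B_c+\eta$ for all $L$, contrary to the definition of $B_c$. So some finite planar set is inadmissible at values $B>B_c$ arbitrarily close to $B_c$. The $q_j$ are positive and continuous in $B$, and $t$ does not depend on $B$. Hence the gas is inadmissible for every $z>1$. Also, each torus that contains such a set has a zero in $[4\alpha',B]$, so $B_L\to B_c$.
\end{proof}

\bigskip

We turn to the geometry of the planar clusters. The \emph{density} of a translation-invariant family of clusters is the sum of $\mu$ over one member of each translation class. Let $\rho(R)$ be the density of the clusters with $\diam C\ge R$, and let $f=\rho(0)$. The idea behind the first bound is that a long path meets of order $R^2$ translates of a large cluster, and each of these increases the weight of the path.

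\begin{lemma}\label{L:upper}
We have $f<\infty$, and $\rho(R)\le K/R^2$ for all $R\ge1$.
\end{lemma}

\begin{proof}
Fix a large constant $R_0$. There are finitely many classes of clusters with $\diam C<R_0$, each of finite mass. So it suffices to treat $R\ge R_0$. By monotone convergence, it suffices to prove a bound that is uniform in $z<1$.

For a site particle $x$, we have $r_x(G)\le z$. The clusters containing $x$ thus have mass at most $-\log(1-z)$. A cluster of diameter at least $R$ contains at least $R$ site particles, so its mass has no power of $z$ below $z^R$. Hence $\rho(R)$ decays exponentially at each $z<1$. Let $v_R(z)$ be the density of the clusters with $R\le\diam C<3R/2$, and put
\[
y(z)=\sup_{R\ge R_0}R^2v_R(z)<\infty .
\]
Let $m_R(z)$ be the density of the clusters of width at least $R$. Rotation symmetry and a geometric sum give
\begin{equation}\label{sandwich}
\tfrac12v_R(z)\le m_R(z)\le\rho(R)\le\tfrac95\,y(z)/R^2 .
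\end{equation}

\emph{Step 1: a sum over paths.} Order all particles in a translation-invariant way, first by horizontal coordinate. Fix a particle $x$, with horizontal coordinate $a$. Let $H$ consist of $x$ and all later particles. For any set $G$, let $G^\circ$ be its part with horizontal coordinate less than $a+R$. Put $d_y(G)=r_y(G)-r_y(G^\circ)$. The clusters of width at least $R$ whose first particle is $x$ have mass
\[
\log\frac{1-r_x(H^\circ)}{1-r_x(H)}=d_x(H)\sum_{n\ge1}\frac1n\sum_{i<n}r_x(H)^i\,r_x(H^\circ)^{n-1-i}.
\]
The last double sum is non-decreasing in $z$.

Let $G$ be finite and $y\in G^\circ$. In (\ref{tree}) for $y$, denote the factors for $G$ by $s_i$, and those for $G^\circ$ by $s_i^\circ$. Then $s_i-s_i^\circ=s_is_i^\circ d_{y_i}(G_i)$. Telescoping the difference of the two products gives
\[
d_y(G)=p_y\sum_i\frac{\Xi(G_i\setminus y_i)}{\Xi(G\setminus y)}\Bigl(\prod_{j\ge i}s_j^\circ\Bigr)d_{y_i}(G_i).
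\]
Iterate this, starting from $x$, until a particle $y'$ with horizontal coordinate at least $a+R$ is reached. There $d_{y'}=r_{y'}$. The ratios of partition functions telescope along the path $\gamma$ that was followed. Their product is $\Xi(G\setminus x\setminus\Gamma)/\Xi(G\setminus x)$, where $\Gamma\supset\gamma\setminus x$ is the set of the other particles that were removed. Every other factor is non-decreasing in both $z$ and $G$. Let $G$ increase to $H$, use (\ref{remove}), and sum over the $x$ in one unit cell. This gives
\begin{equation}\label{paths}
m_R(z)=\sum_\gamma W_\gamma(z)\,e^{M_\gamma(z)},\qquad M_\gamma=\mu_{H\setminus x}(C\text{ meets }\Gamma),
\end{equation}
where each $W_\gamma$ is non-negative and non-decreasing.

\emph{Step 2: $M_\gamma-cR^2v_R$ is non-decreasing on $[1/2,1)$.} Draw paths as polygonal curves, and use the maximum norm. Follow $\gamma$ backwards from its endpoint until the distance from that endpoint first reaches $R/10$. This gives a subpath $\gamma'$ with displacement vector $e$. Let $V$ be a cluster counted by $v_R$. Starting from any of its particles $b$, it contains a path $\beta$ that stops on first reaching distance $R/10$ from $b$. Let $d$ be the displacement of $\beta$.

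Consider the eight images of $V$ under the point group of the lattice. With the two coordinates exchanged or not, the horizontal sign can be chosen so that the image of $b$ lies in the left half of the bounding box. The vertical sign remains free. Among the resulting four images, $|d\times e|$ takes the values $|d_1e_2|+|d_2e_1|$ and $|d_1e_1|+|d_2e_2|$. One of these is at least $R^2/100$. Replace $V$ by the corresponding image.

The real translations that make $\beta$ cross or touch $\gamma'$ form the set $\gamma'-\beta$. Its area is at least $|d\times e|$. To see this, parametrize both curves by $[0,1]$. Their difference induces a map of degree $\pm1$ from the two-torus to $\mathbb R^2/(\mathbb Zd+\mathbb Ze)$, and such a map is onto. Rounding to lattice vectors, we obtain at least $R^2/100$ translates $V'$ of $V$ that have a particle within distance 1 of a particle of $\gamma'$.

Each $V'$ is joined to $\gamma'$ by a chain of at most $n_0$ adjacent particles, where $n_0$ is an absolute constant. Its left side has horizontal coordinate at least
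\[
a+R-\frac R5-\frac32-\frac{3R}4>a+n_0 ,
\]
if $R_0$ is large enough. A translation class arises as an image of at most eight classes. So the clusters $V'$ obtained in this way have total mass at least $R^2v_R/800$, coefficient by coefficient.

If $V'$ misses $\Gamma$, enlarge it by a shortest chain to $\Gamma$. The enlarged cluster lies in $H\setminus x$ and meets $\Gamma$ in exactly one particle. It differs from $V'$ only within $n_0$ steps of that particle. Hence each cluster counted by $M_\gamma$ comes from a bounded number of the $V'$. By (\ref{add}), the mass of the enlarged cluster dominates $\mu(V')$ times the weight of the chain, coefficient by coefficient. That weight is non-decreasing in $z$, and is at least $c$ for $z\ge1/2$. The claim follows.

\emph{Step 3.} By (\ref{paths}) and Step 2,
\begin{equation}\label{growth}
m_R(z)\ge m_R(z')\exp\bigl(cR^2[v_R(z)-v_R(z')]\bigr),\qquad \tfrac12\le z'\le z<1 .
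\end{equation}
Put $y_0=\max\{1,y(1/2)\}$, and suppose that $y(z)>2y_0$. Choose $R$ with $R^2v_R(z)\ge y(z)/2$. By continuity, there is a $z'\in[1/2,z]$ with $R^2v_R(z')=y_0$. Then (\ref{sandwich}) and (\ref{growth}) give
\[
\tfrac95\,y(z)\ge\tfrac12\,y_0\exp\bigl(c\,[y(z)/2-y_0]\bigr).
\]
This bounds $y(z)$ uniformly in $z$, and (\ref{sandwich}) completes the proof.
\end{proof}

The remaining estimates rest on an exact elimination of particles. A \emph{cut} is the set of edge particles on a line of the dual lattice. On the cylinder, we use only the cuts that go around it. The particles of a cut are pairwise non-adjacent, and a cluster that extends to both sides of a cut must meet it.

Let $G$ be a finite admissible set in the plane or on the cylinder, at any $z$. For parallel cuts $D$ and $D'$, put
\[
X_G(D,D')=\mu_G(C\text{ meets both }D\text{ and }D').
\]
Fix a family of parallel cuts, and let $\mathcal D$ be the set of particles of $G$ that lie in them. Define a new gas $G^*$ as follows. It contains the particles of $\mathcal D$, with weight $t$. It also contains one particle for each cluster $C\subset G\setminus\mathcal D$. This particle has weight $p^*_C=1-e^{-\mu(C)}$, and is adjacent only to the particles of $\partial C\cap\mathcal D$. Call it a \emph{bridge} if it is adjacent to two different cuts.

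\begin{lemma}\label{L:block}
The gas $G^*$ is admissible. For consecutive cuts $D,D'$, the clusters of $G^*$ that contain a bridge between $D$ and $D'$ have mass at most $4t^{-2}X_G(D,D')$. For three consecutive cuts,
\begin{equation}\label{quad}
X_G(D,D'')\le8t^{-4}\bigl[X_G(D,D')+X_G(D',D'')\bigr]^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $S\subset\mathcal D$, equation (\ref{mass}) gives
\begin{equation}\label{product}
\Xi(G\setminus\mathcal D\setminus\partial S)=\prod_{C\subset G\setminus\mathcal D}\bigl(1-p^*_C\,\mathbf 1[S\cap\partial C=\emptyset]\bigr).
\end{equation}
Multiply by $(-t)^{|S|}$ and sum over $S$. This shows that $\Xi(G\setminus U)=\Xi(G^*\setminus U)$ for every $U\subset\mathcal D$. The identity persists when the weights on $\mathcal D$ are lowered to zero, where $G^*$ is clearly admissible. So $G^*$ is admissible by the continuity principle. By inclusion and exclusion in (\ref{remove}), the quantities $X$ are the same for $G$ and for $G^*$.

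Consider the clusters of $G^*$ that contain a bridge between $D$ and $D'$. Sort them into four classes, according to which of these two cuts they meet. For each cut that is missed, add the first particle of that cut which is adjacent to the cluster. This map is injective on each class, and its images meet both cuts. By (\ref{add}), the total mass is at most $(1+1/t)^2X_G(D,D')\le4t^{-2}X_G(D,D')$.

Finally, a cluster of $G^*$ that meets $D$ and $D''$ contains a bridge on each side of $D'$. Lemma \ref{L:two}, applied to the set of all these bridges, gives (\ref{quad}).
\end{proof}

Inequality (\ref{quad}) yields a finite-size criterion, by a continuity argument of the type used in percolation.

\begin{lemma}\label{L:lower}
For every integer $R\ge1$, we have $\rho(R)\ge c/R^2$.
\end{lemma}

\begin{proof}
Put $R_j=3^jR$. For a finite admissible planar set $G$, let $a_j$ be the maximum, over the squares $b$ of side $R_j$, of
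\[
\mu_G(C\text{ meets }b,\ R_j\le\diam C<R_{j+1}).
\]
For a given square, the clusters counted by $a_{j+1}$ lie in a square $b'$ of side $21R_j$. Each of them meets three consecutive cuts from a horizontal or a vertical family with spacing $R_j$. There are boundedly many such triples in $b'$. A cluster in $b'$ that meets two consecutive cuts has diameter in $[R_j,R_{j+3})$. Applying (\ref{quad}) in $G\cap b'$ therefore gives
\[
a_{j+1}\le K_0\,(a_j+a_{j+1}+a_{j+2})^2 ,
\]
where $K_0$ depends only on $t$. Put $\varepsilon=1/(18K_0)$. If $a_j\le\varepsilon$ for all $j\ge0$, it follows that $a_j\le\varepsilon/2$ for all $j\ge1$.

Suppose that, at $z=1$, the quantity $a_0$ for the whole plane is less than $\varepsilon$. It involves only finitely many classes of clusters. So there is a $z_*>1$ at which all sets of diameter less than $3R$ are admissible, and at which $a_0\le\varepsilon$ still holds. By Lemma \ref{L:crit}, some finite $G$ first loses admissibility at a value $z_G\le z_*$. Then $\Xi(G)\to0$ as $z\uparrow z_G$.

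On $[0,z_G)$, the function $\max_{j\ge1}a_j$ is continuous, starts at zero, and never lies in $(\varepsilon/2,\varepsilon]$. So it never exceeds $\varepsilon/2$. The clusters in $G$ of diameter at least $R$ thus have bounded total mass. So do the smaller ones, by the choice of $z_*$. Hence $-\log\Xi(G)$ stays bounded, which is a contradiction.

We conclude that $a_0\ge\varepsilon$ in the plane at $z=1$. At most $25R^2$ translates of a cluster of diameter less than $3R$ meet a square of side $R$. So $\rho(R)\ge\varepsilon/(25R^2)$.
\end{proof}

\bigskip

We now pass to the cylinder, beginning with the ground state energy. Let $f_N$ be the mass per site of all clusters on the cylinder. Let $\rho_N(R)$ be the mass per site of those of width at least $R$. For an integer $R\ge1$, let $X_N(R)$ be the mass of the clusters on the infinite cylinder that meet two given cuts at distance $R$.

\begin{lemma}\label{L:cyl}
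For all $N\ge3$ and $R\ge1$,
\[
X_N(R)\le KN/R,\qquad c/N^2\le f-f_N\le K/N^2 .
\]
\end{lemma}

\begin{proof}
By (\ref{mass}), a mass per site is the sum of $p^F/|F|$ over the relevant forests rooted in one unit cell. Lifting to the plane is injective on forests, and preserves weight, size and width. So $\rho_N(R)\le\rho(R)$, and $f-f_N$ is the contribution of the planar forests that are not lifts.

Consider a planar forest of height less than $N-2$. Its labels and their neighbours project injectively, so it is a lift. Lemma \ref{L:upper} now gives $f-f_N\le\rho(N-2)\le K/N^2$.

A cluster of width $\ell\ge R$ has at most $\lfloor\ell-R\rfloor+1$ horizontal translates that meet both cuts. Hence
\[
X_N(R)\le N\sum_{j\ge0}\rho_N(R+j)\le KN/R .
\]
In the other direction, a cluster of width at least $3R$ has at least $R$ horizontal translates that meet two given cuts at distance $2R$. Apply (\ref{quad}) to finite portions of the cylinder and pass to the limit. This gives
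\[
NR\,\rho_N(3R)\le X_N(2R)\le KX_N(R)^2\le KN^2/R^2 .
\]
In the plane, the clusters of width at least $3R$ have density at least $\rho(3R)/2$. By Lemma \ref{L:lower},
\[
f-f_N\ge\tfrac12\rho(3R)-\rho_N(3R)\ge c/R^2-KN/R^3 .
\]
Taking $R$ to be a large fixed multiple of $N$ finishes the proof.
\end{proof}

To treat the excited states, we use the transfer matrix of the gas. Let $Q$ be the set of particles strictly between two neighbouring cuts $D$ and $D'$. Identify these cuts by translation. For $S\subset D$ and $S'\subset D'$, define
\[
\widetilde T(S',S)=(-t)^{|S|}\,\Xi(Q\setminus\partial S\setminus\partial S').
\]
By (\ref{map}), $\Tr T^M=\Tr(g^N\widetilde T)^M$ for all $M\ge3$. Both matrices have size $2^N$, so they have the same eigenvalues with the same multiplicities. Put $\Lambda_*=g^Ne^{-Nf_N}$.

\begin{lemma}\label{L:PF}
The numbers $\Lambda_k/\Lambda_*$ consist of $1$, together with the eigenvalues of a matrix of size $2^N-1$ whose entries are strictly positive.
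\end{lemma}

\begin{proof}
Let $H$ be the set of particles to the left of $D$. Then $H'=H\cup D\cup Q$ is the set to the left of $D'$. Each cluster has exactly one horizontal translate that lies in $H'$ and meets $D\cup Q$. These translates have total mass $Nf_N<\infty$. For $U\subset D$, define
\[
b_U(S)=\mathbf 1[S\cap U=\emptyset]\,\exp\mu_H(C\text{ meets }\partial S).
\]
These $2^N$ functions form a basis. If $H$ is truncated far to the left, then
\[
\sum_S\widetilde T(S',S)\,\mathbf 1[S\cap U=\emptyset]\,\Xi(H\setminus\partial S)=\Xi(H'\setminus U\setminus\partial S').
\]
Divide by $\Xi(H)$, use (\ref{remove}), and remove the truncation. The result is
\[
(\widetilde Tb_U)(S')=e^{-Nf_N}\,b_\emptyset(S')\,
\exp\sum_{\substack{C\subset H'\\ C\cap U\ne\emptyset}}\mu(C)\,\mathbf 1[S'\cap\partial C=\emptyset].
\]
Expanding the exponential gives $\widetilde Tb_U=e^{-Nf_N}\sum_{U'}P(U',U)\,b_{U'}$, with $P\ge0$. For $U=\emptyset$, it gives $\widetilde Tb_\emptyset=e^{-Nf_N}b_\emptyset$. So $P$ is block triangular.

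Suppose that $U$ and $U'$ are non-empty. Some cluster in $D\cup Q$ meets $U$ and has $\partial C\cap D'=U'$. To build one, take the ring of vertical edges in $Q$, joined by site particles. Attach to it one edge of $U$, through a further site particle. For each $e'\in U'$, attach a site particle whose set of edges consists of $e'$ and one vertical edge. This cluster has positive mass by (\ref{add}), so $P(U',U)>0$.
\end{proof}

The next lemma controls all the eigenvalues at once. Since $T$ is not a normal matrix, a bound on the traces of its powers would not be enough. We bound a Hilbert--Schmidt norm instead.

\begin{lemma}\label{L:HS}
For all $N\ge3$ and all integers $R\ge1$,
\begin{equation}\label{HS}
\sum_k|\Lambda_k/\Lambda_*|^{2R}\le\exp(K_1N/R),
\end{equation}
where $K_1$ depends only on $J$.
\end{lemma}

\begin{proof}
Place cuts at spacing $R$, dividing the cylinder into identical blocks, and form the gas of Lemma \ref{L:block}. Put $\xi=4t^{-2}X_N(R)$.

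Let $Y$ consist of one cut $D$, the non-bridges adjacent to it, and those new particles of one block that are adjacent to no cut. Put $\lambda=\Xi(Y)$. For $U\subset D$, put $h(U)=\Xi(Y\setminus U)/\lambda$. By (\ref{remove}),
\[
1\le h(U\cup U')\le h(U)\,h(U').
\]
For a set $\mathcal C$ of bridges in one block, let $U_-(\mathcal C)$ and $U_+(\mathcal C)$ be the sets of its neighbours in the left and right cuts. Let $p^*(\mathcal C)$ be the product of its weights.

Apart from the factor $(-t)^{|S|}$, the entries of $\widetilde T^R$ are the products (\ref{product}) for one block. In $\Tr\widetilde T^{Rn}$, expand the factors that belong to bridges, and then sum over the occupied set in each cut. This gives $\Tr\widetilde T^{Rn}=\lambda^n\Tr\mathcal M^n$ for all $n\ge1$, where
\[
\mathcal M(\mathcal C,\mathcal C')=(-1)^{|\mathcal C|}\,p^*(\mathcal C)\;h\bigl(U_+(\mathcal C)\cup U_-(\mathcal C')\bigr).
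\]
So $\widetilde T^R$ and $\lambda\mathcal M$ have the same non-zero eigenvalues, with multiplicities.

Put $h_\pm(\mathcal C)=\prod_{C\in\mathcal C}h(U_\pm(C))$ and $a=p^*h_+h_-$. Conjugate $\mathcal M$ by the diagonal matrix with entries $(h_-/(p^*h_+))^{1/2}$. The new entries have modulus at most $\sqrt{a(\mathcal C)a(\mathcal C')}$. The Hilbert--Schmidt norm of the new matrix is therefore at most
\[
\sum_{\mathcal C}a(\mathcal C)=\prod_C\bigl(1+a(C)\bigr)\le\exp\sum_Ca(C),
\]
where $C$ runs over the bridges of one block.

Now $a(C)$ equals $r_C$ in the gas made of $C$ and the two copies of $Y$ that bound its block. By Lemmas \ref{L:two} and \ref{L:block}, $\sum_Ca(C)\le\xi$. The sum of the squared moduli of the eigenvalues of a matrix is at most its squared Hilbert--Schmidt norm. Hence
\[
\sum_k|\Lambda_k/g^N|^{2R}\le\lambda^2e^{2\xi}.
\]

It remains to bound $\lambda$. Let $G$ consist of $n$ consecutive blocks and their $n+1$ cuts. Then $\log\Xi(G)=-nRNf_N+o(n)$. By Lemma \ref{L:block}, deleting all the bridges from $G^*$ raises $\log\Xi$ by at most $n\xi$. What is left consists of $n-1$ non-interacting copies of $Y$, and end pieces that do not depend on $n$. Letting $n\to\infty$ gives $\lambda\le e^{-RNf_N+\xi}$. The sum in (\ref{HS}) is thus at most $e^{4\xi}$, and Lemma \ref{L:cyl} completes the proof.
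\end{proof}

\begin{proof}[Proof of the Theorem]
By Lemma \ref{L:PF}, one term in (\ref{HS}) equals 1. Letting $R\to\infty$ shows that all the other eigenvalues have modulus less than $\Lambda_*$. So $\Lambda_0=\Lambda_*$. Part (a) follows from Lemma \ref{L:cyl}, with $e_\infty=f-\log g$. Part (b) follows from the Perron--Frobenius theorem, applied to the positive matrix of Lemma \ref{L:PF}.

For (c), write
\[
x_k=E_k-E_0,\qquad \ell=\log(k+1),\qquad \Theta(M)=\sum_je^{-Mx_j}.
\]
Note that $\log2\le\ell\le N$. By (\ref{HS}),
\[
(k+1)\,e^{-2Rx_k}\le\Theta(2R)\le e^{K_1N/R}.
\]
Choose $R=\lceil2K_1N/\ell\rceil$, which is at most $(2K_1+1)N/\ell$. Then $x_k\ge\ell/(4R)\ge c\,\ell^2/N$.

For the upper bound, we exchange the two directions of the torus, as in Cardy's counting of states \cite{Cardy86}. Apply Lemma \ref{L:PF} with circumference $M\ge3$. Powers of a positive matrix have positive trace, so
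\[
Z_{N,M}=Z_{M,N}\ge g^{NM}e^{-NMf_M}.
\]
By Lemma \ref{L:cyl},
\[
\Theta(M)\ge\frac{Z_{N,M}}{\Lambda_0^M}\ge e^{NM(f_N-f_M)}\ge\exp\Bigl(\frac{cN}M-\frac{KM}N\Bigr).
\]
Take $R=\lfloor\eta N/\ell\rfloor$, where $\eta>0$ is a small constant, and suppose first that $R\ge1$. For $M=4R$, the last exponent is at least $c\ell/(4\eta)-4K\eta/\ell$. If $\eta$ is small enough, this is at least $\ell$. Therefore
\[
k+1\le\Theta(4R)\le k+e^{-2Rx_k}\,\Theta(2R)\le k+e^{-2Rx_k+K_1N/R}.
\]
Since $R\ge\eta N/(2\ell)$, it follows that $x_k\le K_1N/(2R^2)\le K\ell^2/N$.

If $R=0$, then $\ell>\eta N$. The matrix $T$ is the product of a diagonal matrix, with entries of modulus in $[e^{-JN},e^{JN}]$, and the $N$-th tensor power of a symmetric matrix with eigenvalues $2\cosh J$ and $2\sinh J$. Comparing its extreme singular values gives $x_k\le N\log(e^{2J}\coth J)\le K\ell^2/N$.
\end{proof}

In conclusion, under condition (\ref{H}) the square-lattice Ising model has the spectrum of a critical point at its Yang-Lee edge. The ground state energy has a negative correction of exact order $1/N$. Each excitation energy is of exact order $1/N$, the first excited level is non-degenerate, and the higher levels grow at the rate given by Cardy's formula. Three questions remain open here: the extension to all temperatures above the critical one, the extension to the quantum chain, and the convergence to the exact $(A_4,A_1)$ values that the measurements of \cite{WM} support.

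\begin{thebibliography}{99}
\bibitem{YL} C. N. Yang and T. D. Lee, Phys. Rev. \textbf{87}, 404 (1952); T. D. Lee and C. N. Yang, Phys. Rev. \textbf{87}, 410 (1952).
\bibitem{Fisher} M. E. Fisher, Phys. Rev. Lett. \textbf{40}, 1610 (1978).
\bibitem{Cardy85} J. L. Cardy, Phys. Rev. Lett. \textbf{54}, 1354 (1985).
\bibitem{Uzelac} K. Uzelac and R. Jullien, J. Phys. A \textbf{14}, L151 (1981).
\bibitem{ISZ} C. Itzykson, H. Saleur and J.-B. Zuber, Europhys. Lett. \textbf{2}, 91 (1986).
\bibitem{Gehlen} G. von Gehlen, J. Phys. A \textbf{24}, 5371 (1991).
\bibitem{WM} T. Wydro and J. F. McCabe, \emph{Excitation spectrum at the Yang-Lee edge singularity of the 2D Ising model}, arXiv:cond-mat/0510190.
\bibitem{XZ} H.-L. Xu and A. Zamolodchikov, \emph{2D Ising field theory in a magnetic field: the Yang-Lee singularity}, arXiv:2203.11262.
\bibitem{AT} E. Arguello Cruz and G. Tarnopolsky, \emph{Quantum models with the Yang-Lee phase transition}, arXiv:2606.19732.
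\bibitem{Ardonne} E. Ardonne, J. Gukelberger, A. W. W. Ludwig, S. Trebst and M. Troyer, \emph{Microscopic models of interacting Yang-Lee anyons}, arXiv:1012.1080.
\bibitem{BDP} Z. Bajnok, O. el Deeb and P. A. Pearce, \emph{Finite-volume spectra of the Lee-Yang model}, arXiv:1412.8494.
\bibitem{PR} H. Peters and G. Regts, \emph{Location of zeros for the partition function of the Ising model on bounded degree graphs}, arXiv:1810.01699.
\bibitem{CJN} F. Camia, J. Jiang and C. M. Newman, \emph{Monotonicity of Ursell functions in the Ising model}, Commun. Math. Phys. \textbf{401} (2023), arXiv:2207.12247.
\bibitem{JN} J. Jiang and C. M. Newman, \emph{Thermodynamic limit of the first Lee-Yang zero}, Comm. Pure Appl. Math. \textbf{77} (2024).
\bibitem{BCS} N. Borgnia, J.-H. Chung and J. Shapiro, \emph{Comparing the Lee-Yang gap with the mass gap in the sub-critical planar Ising model}, arXiv:2609.25348.
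\bibitem{Cardy86} J. L. Cardy, Nucl. Phys. B \textbf{270}, 186 (1986).
\bibitem{KF} D. A. Kurtze and M. E. Fisher, Phys. Rev. B \textbf{20}, 2785 (1979).
\bibitem{LF} S.-N. Lai and M. E. Fisher, J. Chem. Phys. \textbf{103}, 8144 (1995).
\bibitem{PF} Y. Park and M. E. Fisher, Phys. Rev. E \textbf{60}, 6323 (1999).
\bibitem{Shearer} J. B. Shearer, Combinatorica \textbf{5}, 241 (1985).
\bibitem{SS} A. D. Scott and A. D. Sokal, J. Stat. Phys. \textbf{118}, 1151 (2005).
\bibitem{Weitz} D. Weitz, in \emph{Proc. 38th ACM Symposium on Theory of Computing}, 140 (2006).
\bibitem{BK} J. van den Berg and H. Kesten, J. Appl. Probab. \textbf{22}, 556 (1985).
\bibitem{Wegner} F. J. Wegner, Physica \textbf{68}, 570 (1973).
\bibitem{Godsil} C. D. Godsil, J. Graph Theory \textbf{5}, 285 (1981).
\bibitem{Watanabe} Y. Watanabe, \emph{A covering conjecture for the first Lee-Yang zero of the ferromagnetic Ising model}, arXiv:2612.02542.
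\end{thebibliography}

\end{document}
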